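\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\wt}{\widetilde}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{antheo}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{notn}[prop]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{claim}[prop]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{A Bestvina--Brady theorem for fundamental groups of smooth
projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the homological finiteness properties of the fundamental
group of a smooth complex projective variety can depend on the coefficient
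ring. Every dependence exhibited by a finitely presented Bestvina--Brady
group which is not of type $\FP_\infty(\QQ)$ occurs. The groups come from
irrational pencils on aspherical varieties with quotient singularities.
\end{abstract}

\section{Introduction}

The theorem of Bestvina and Brady \cite{BB} attaches to a finite flag
complex~$L$ a group which is of type $\FP_k$ over a ring~$R$ exactly when
the reduced homology of~$L$ with coefficients in~$R$ vanishes in degrees
less than~$k$. This group is finitely presented exactly when $L$ is simply
connected. In particular the finiteness properties of a finitely presented
group may be very different over~$\QQ$ and over~$\FF_p$.

Our aim is to decide whether this can happen for a \emph{projective group},
that is, for the fundamental group of a smooth complex projective variety.
The Bestvina--Brady groups themselves are of no help, since only free
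abelian ones are projective \cite{DPS1}.

Projective groups which are not of type $\FP_\infty$ were first constructed
by Dimca, Papadima and Suciu \cite{DPS2}, in answer to a question of
Koll\'ar \cite[\S0.3.1]{Ko2}. They are the fundamental groups of the smooth
fibers of maps from products of curves to an elliptic curve (see also
\cite{Kap}). Further examples were given in \cite{BL}, \cite{Ll},
\cite{NP} and~\cite{LP2}. Llosa Isenrich and Py used holomorphic forms on
ball quotients and on their ramified covers to produce subgroups of
hyperbolic groups with exotic finiteness properties \cite{LP1,LP2}. None of
these works separates two coefficient rings. To our knowledge it has been
open whether a projective, or even K\"ahler, group of type $\FP_k(\QQ)$
must be of type $\FP_k(\ZZ)$. A pencil with isolated critical points on an
aspherical manifold cannot give a counterexample, because its Milnor fibers
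are bouquets of spheres.

We use instead pencils on \emph{singular} aspherical varieties. We divide a
ramified cover of a ball quotient by an automorphism of prime order~$p$
with isolated fixed points. When these points are far apart, the quotient is
aspherical as a topological space, and not only as an orbifold. Its
singularities do not prevent the groups involved from being projective. But
they turn some Milnor fibers into spaces which have, in a large range of
degrees, the homology of a suspension of an infinite lens space.

We obtain the following statement (Theorem~\ref{t:main} below).

\begin{antheo}
Let $L$ be a finite simply connected complex with $\wt H_*(L;\QQ)\neq0$.
There is a smooth complex projective surface whose fundamental group~$G_L$
satisfies, for every non-zero commutative ring~$R$ and every $k\geq1$,
\begin{equation*}
 G_L\text{ is of type }\FP_k(R)\quad\Longleftrightarrow\quad
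 \wt H_i(L;R)=0\text{ for all }i<k.
\end{equation*}
\end{antheo}

For instance, for every prime~$p$ and every $k\geq3$, there is a projective
group which is of type $\FP_k(\ZZ[1/p])$, hence $\FP_k(\QQ)$, and is not of
type $\FP_3(\FF_p)$, hence not $\FP_3(\ZZ)$. The degree~$3$ is optimal,
since projective groups are finitely presented. Our method does not treat
rationally acyclic complexes (see Remark~\ref{r:acyclic}).

In section~\ref{s:prelim} we recall what we need on ball quotients and
construct the ramified cover. In section~\ref{s:rot} we study the group
generated by the rotations about the fixed points, and in
section~\ref{s:asph} we deduce that the quotient is aspherical. Sections
\ref{s:pencil} and~\ref{s:local} deal with the global and the local
topology of the pencils. The theorem is proved in section~\ref{s:main}.

\begin{notn}
\begin{enumerate}
\item Varieties are complex. Rings are commutative, with $1\neq0$. Homology
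has integer coefficients unless a ring is indicated.
\item A group $G$ is of type $\FP_k(R)$ if there is an exact sequence
$P_k\to\dots\to P_0\to R\to0$ of $RG$-modules with all $P_i$ finitely
generated and projective.
\item The universal cover of a space $S$ is denoted by $\wt S$.
\item In a CAT$(-1)$ space, $[a,b]$ is the geodesic from $a$ to~$b$,
$\angle_y(a,b)$ is the Alexandrov angle at~$y$, and $N_c(A)$ is the closed
$c$-neighborhood of~$A$. The set $A$ is \emph{$c$-quasiconvex} if
$[a,b]\subset N_c(A)$ for all $a,b\in A$. We refer to \cite{BH} for these
notions.
\end{enumerate}
\end{notn}

\section{Preliminaries}
\label{s:prelim}

\subsection{General setup}

We fix an integer $n\geq3$ and a prime~$p$. Let
$K=\QQ(\sqrt{-1},\sqrt2)$, with ring of integers~$\mathcal O$, and consider
on $\CC^{n+1}$ the Hermitian form
\begin{equation*}
 \langle z,z\rangle=-\sqrt2\,|z_0|^2+|z_1|^2+\dots+|z_n|^2 .
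\end{equation*}
An automorphism $\sigma$ of~$K$ with $\sigma(\sqrt2)=-\sqrt2$ carries it to
a positive definite form. Let $\BB$ be the ball of negative lines, with its
invariant metric of sectional curvature between $-4$ and~$-1$. For $N\geq3$
let $\Gamma(N)$ be the group of unitary matrices with entries
in~$\mathcal O$ which are congruent to the identity modulo~$N$. It acts
freely and cocompactly on~$\BB$. It is a congruence arithmetic lattice of
the simplest type, and $\Gamma(N)\backslash\BB$ is a projective manifold.

Let $e_0,\dots,e_n$ be the standard basis. For $1\leq i\leq n$, let
$\mathcal H_i$ be the set of complex hyperplanes $(\gamma e_i)^\perp$
of~$\BB$, where $\gamma\in\Gamma(N)$. The following congruence argument is
standard.

\begin{claim}
\label{c:arr}
If $N$ is large, two distinct members of the same family $\mathcal H_i$ are
at distance greater than~$40$, and two members of different families are
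disjoint or orthogonal.
\end{claim}

\begin{proof}
Let $\gamma\in\Gamma(N)$, $1\leq i,j\leq n$ and
$c=\langle\gamma e_i,e_j\rangle$. Then $c-\delta_{ij}\in N\mathcal O$, and
$|\sigma(c)|\leq1$ by the Cauchy--Schwarz inequality. If $c=\delta_{ij}$,
then $\gamma e_i$ is orthogonal to~$e_j$ when $i\neq j$. When $i=j$ it
equals~$e_i$, by the case of equality. If $c\neq\delta_{ij}$, the norm of
$c-\delta_{ij}$ is at least~$N^4$, so that $|c|\geq N^2/2-1$. The two
hyperplanes are then disjoint, and the hyperbolic cosine of their distance
is~$|c|$.
\end{proof}

We fix such an~$N$ and put $Y_0=\Gamma(N)\backslash\BB$. In any finite
\'etale cover of~$Y_0$, the family $\mathcal H_i$ defines a smooth totally
geodesic divisor, which we denote by~$D_i$. These divisors cross normally
and orthogonally. The set $D_1\cap\dots\cap D_n$ is finite, and it contains
the image of the line spanned by~$e_0$.

\subsection{Maps to elliptic curves}

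We use two results on the Albanese variety of $\Gamma(N')\backslash\BB$,
for $N'$ sufficiently divisible. By Kazhdan \cite{Kaz}, it is not zero. By
Liu \cite[Theorem~1.1 and \S4.1]{Liu}, who extended work of Murty and
Ramakrishnan \cite{MR}, it is isogenous to a product of abelian varieties
with complex multiplication, each of which has a CM type induced from the
reflex of a CM type of~$K$.

Each of the four CM types of our field~$K$ is induced from $\QQ(\sqrt{-1})$
or from $\QQ(\sqrt{-2})$. The reflex fields are therefore imaginary
quadratic, and the Albanese variety is isogenous to a product of elliptic
curves. Hence there is a non-constant holomorphic map from
$\Gamma(N')\backslash\BB$ to an elliptic curve~$E$. We fix this curve.

The next lemma is proved by the argument which Eyssidieux \cite{Eys} and
Llosa Isenrich and Py \cite{LP1} apply to the Albanese map.

\begin{lem}
\label{l:imm}
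Some finite \'etale cover of~$Y_0$ admits a holomorphic immersion into a
power~$E^q$.
\end{lem}

\begin{proof}
Let $u\colon\BB\to E$ be non-constant, holomorphic and
$\Gamma(N')$-invariant. The unitary matrices with entries in~$K$
commensurate $\Gamma(N')$. They are dense in $\mathrm U(n,1)$, which acts
transitively on the tangent lines of~$\BB$. So for every non-zero tangent
vector~$v$, one of these matrices~$\gamma$ satisfies
$d(u\circ\gamma)(v)\neq0$. By compactness, finitely many matrices
$\gamma_1,\dots,\gamma_s$ suffice for all vectors based in a compact
fundamental set for~$\Gamma(N)$.

Let $\Gamma'$ be a normal subgroup of finite index of~$\Gamma(N)$ contained
in all the groups $\gamma_j^{-1}\Gamma(N')\gamma_j$. The maps
$u\circ\gamma_j\circ\delta$, with $1\leq j\leq s$ and
$\delta\in\Gamma(N)/\Gamma'$, are the components of an immersion of
$\Gamma'\backslash\BB$.
\end{proof}

\subsection{A ramified cover}
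\label{s:cover}

Stover and Toledo proved the following
(\cite[Theorem~1.5 and Proposition~5.1]{ST}; see also
\cite[Theorem~4.2]{LP2}). Let $D$ be a smooth totally geodesic divisor in
the quotient of the ball by a torsion-free cocompact congruence lattice of
the simplest type. Then, for any $d\geq2$, some finite \'etale cover of this
quotient has a cyclic cover of degree~$d$ branched exactly along the
preimage of~$D$.

We apply this to each~$D_i$, with $d=p$, and combine it with
Lemma~\ref{l:imm}. We get a connected finite \'etale cover~$Y$ of~$Y_0$, an
immersion $Y\to E^q$, and cyclic covers $Z_i\to Y$ of degree~$p$ branched
along~$D_i$. Let $\tau_i$ generate the Galois group of~$Z_i$. Put
\begin{equation*}
 Z=Z_1\times_Y\dots\times_YZ_n,\qquad \tau=(\tau_1,\dots,\tau_n),\qquad
 X=Z/\langle\tau\rangle .
\end{equation*}
The projective variety $Z$ is smooth, since the $D_i$ cross normally. It is
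connected, since it has a single point above each point of
$D_1\cap\dots\cap D_n$. These points are the fixed points of~$\tau$. Thus
$X$ is a projective variety with isolated cyclic quotient singularities.

\begin{lem}
\label{l:f}
There is a $\tau$-invariant holomorphic map $f\colon Z\to E$ with finitely
many critical points.
\end{lem}

\begin{proof}
We use a dimension count of Simpson \cite{Sim} (see also \cite{LP1}). The
composite map $a\colon Z\to Y\to E^q$ is finite and $\tau$-invariant. The
locus where $da$ has rank~$j$ has an image of dimension at most~$j$, so it
has dimension at most~$j$. Hence the set of pairs
$(z,\lambda)\in Z\times(\CC^q)^*$ with $\lambda\circ da_z=0$ has dimension
at most~$q$. Its fiber is therefore finite over every $\lambda$ in a
non-empty Zariski open subset of~$(\CC^q)^*$. This subset contains a point
$\lambda$ with integer coordinates, which defines a homomorphism
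$E^q\to E$. We take $f=\lambda\circ a$.
\end{proof}

\subsection{Homological description of finiteness properties}

We shall use the following standard criterion.

\begin{lem}
\label{l:FP}
Let $S$ be a finite connected complex with fundamental group~$G$. Suppose
that $\wt H_i(\wt S;R)=0$ for $i<e$ and that $\wt H_e(\wt S;R)$ is not a
finitely generated $RG$-module. Then $G$ is of type $\FP_k(R)$ if and only
if $k\leq e$.
\end{lem}

\begin{proof}
The cellular chains of~$\wt S$ give an exact sequence
$C_e\to\dots\to C_0\to R\to0$ in which the $C_i$ are finitely generated free
$RG$-modules. So $G$ is of type $\FP_e(R)$. If it were of type
$\FP_{e+1}(R)$, the module of $e$-cycles would be finitely generated
\cite[VIII.4.3]{Br}, and so would be its quotient $\wt H_e(\wt S;R)$.
\end{proof}

\section{Rotations}
\label{s:rot}

We give $Z$ the length metric pulled back from~$Y$. Consider a cover of a
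Riemannian manifold of curvature at most~$-1$ which is branched along
mutually orthogonal totally geodesic submanifolds of real codimension two,
and is locally a fiber product of cyclic covers. Such a cover is locally
CAT$(-1)$ (Gromov \cite[\S4.4]{Gr}, Allcock \cite[\S3]{All}). Hence $\wt Z$
is a proper CAT$(-1)$ space.

Let $\Lambda$ be the group of all lifts to~$\wt Z$ of the powers of~$\tau$.
It acts properly by isometries, and $\Lambda\backslash\wt Z=X$. Let
$P\subset\wt Z$ be the preimage of the fixed set of~$\tau$. The
stabilizer~$\Lambda_x$ of a point~$x$ has order~$p$ if $x\in P$ and is
trivial otherwise.

\begin{claim}
\label{c:rot}
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Distinct points of~$P$ are at distance at least~$40$.
\item If $x\in P$, $g\in\Lambda_x-\{1\}$ and $z\neq x$, then
$\angle_x(z,gz)=\pi$.
\end{enumerate}
\end{claim}

\begin{proof}
The map $Z\to Y$ lifts to a $1$-Lipschitz map $\wt Z\to\BB$. The image~$y$
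of a point $x\in P$ lies on one hyperplane of each family~$\mathcal H_i$. We
identify $\BB$ with the unit ball so that $y$ is the origin and these
hyperplanes are the coordinate hyperplanes. By Claim~\ref{c:arr}, no other
hyperplane of the families meets the open ball~$\Omega$ of radius~$40$
about~$y$. The part of $Z\times_Y\BB$ above~$\Omega$ is therefore
\begin{equation*}
 \{\,w\in\CC^n\mid(w_1^p,\dots,w_n^p)\in\Omega\,\}.
\end{equation*}
This set is contractible and contains only one fixed point of~$\tau$. It
lifts homeomorphically to a neighborhood of~$x$ in~$\wt Z$, which contains
the open ball of radius~$40$ about~$x$. This proves~(i).

In these coordinates $g$ multiplies each~$w_i$ by a $p$-th root of unity
different from~$1$. The geodesics from~$x$ start as lifts of radial
segments. Replace the metric of~$\BB$ by the Euclidean metric which agrees
with it at~$y$. The pulled back metric becomes a product of $n$ flat cones
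of angle $2\pi p$, and $g$ rotates each of them by an angle between $2\pi$
and $2\pi(p-1)$. In each cone, hence in the product, $g$ moves a point at
distance~$t$ from the vertex by exactly~$2t$. The ratio of the two metrics
tends to~$1$ at~$x$. So the point of $[x,z]$ at distance~$t$ from~$x$ is
moved by $2t+o(t)$ in~$\wt Z$. This proves~(ii).
\end{proof}

Let $W$ be the normal subgroup of~$\Lambda$ generated by the
groups~$\Lambda_x$, $x\in P$.

\begin{prop}
\label{p:free}
There is a subset $P_0\subset P$ such that $W$ is the free product of the
groups $\Lambda_x$, $x\in P_0$.
\end{prop}

This belongs to Gromov's theory of rotation families. Our proof is the
windmill argument of Dahmani, Guirardel and Osin \cite[\S5]{DGO}. Their
``very rotating'' hypothesis differs from Claim~\ref{c:rot}(ii), so we give
the details.

Comparison with the hyperbolic plane gives two facts. First, each side of a
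triangle lies in the $1$-neighborhood of the two others. Each side of a
quadrilateral therefore lies in the $2$-neighborhood of the three others.
Second, since $\cosh3>1/\sin(\pi/16)$,
\begin{equation}
\label{e:angle}
 \angle_y(a,b)\geq\pi/8\quad\Longrightarrow\quad d(y,[a,b])\leq3 .
\end{equation}

\begin{lem}
\label{l:broken}
Let $y_0,\dots,y_{k+1}$ be points of~$\wt Z$, with $k\geq1$ and consecutive
points distinct. Suppose that $d(y_i,y_{i+1})>6$ for $1\leq i<k$ and that
$\angle_{y_i}(y_{i-1},y_{i+1})\geq\pi/2$ for $1\leq i\leq k$. Then
$y_0\neq y_{k+1}$, and $[y_0,y_{k+1}]$ lies in the $3$-neighborhood of
$\bigcup_i[y_i,y_{i+1}]$.
\end{lem}

\begin{proof}
Suppose that a triangle $uvw$ has angles at least $\pi/8$ at $u$ and at~$v$.
By~\eqref{e:angle} we have $d(w,v)\geq d(w,u)+d(u,v)-6$, and likewise with
$u$ and~$v$ exchanged. Adding these inequalities gives $d(u,v)\leq6$.

We show by induction that $y_i\neq y_0$ and
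$\angle_{y_i}(y_0,y_{i-1})<\pi/8$ for $1\leq i\leq k$. This is clear for
$i=1$. If it holds for~$i$, then $\angle_{y_i}(y_0,y_{i+1})>3\pi/8$, so that
$y_{i+1}\neq y_0$. If moreover $i<k$, the first paragraph gives
$\angle_{y_{i+1}}(y_0,y_i)<\pi/8$.

The same argument applies from the other end. Thus
$\angle_{y_i}(y_0,y_{k+1})>\pi/4$ for $1\leq i\leq k$.
By~\eqref{e:angle}, $y_i$ is within distance~$3$ of a point~$y_i'$ of
$[y_0,y_{k+1}]$. Put $y_0'=y_0$ and $y_{k+1}'=y_{k+1}$. The segments
$[y_i',y_{i+1}']$ cover $[y_0,y_{k+1}]$. By convexity of the metric, each
lies in the $3$-neighborhood of $[y_i,y_{i+1}]$.
\end{proof}

For $A\subset\wt Z$, let $W_A$ be the group generated by the $\Lambda_x$
with $x\in P\cap A$.

\begin{dfn}
A \emph{windmill} is a non-empty closed $2$-quasiconvex set $A\subset\wt Z$
which is $W_A$-invariant and satisfies $d(x,A)\geq10$ for all $x\in P-A$.
\end{dfn}

\begin{lem}
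\label{l:wind}
For every windmill~$A$ there is a windmill $A'\supset N_7(A)$ such that
$W_{A'}$ is the free product of~$W_A$ and of groups~$\Lambda_x$ indexed by a
subset of $P-A$.
\end{lem}

\begin{proof}
Let $Q=\{\,x\in P-A\mid d(x,A)\leq17\,\}$. We call \emph{bridge} any
shortest segment from a point of~$Q$ to~$A$, and \emph{foot} its endpoint
in~$A$. Let $A_1$ be the union of~$A$ and all the bridges. It is
$W_A$-invariant. It is $4$-quasiconvex, as one sees from the quadrilateral
formed by two of its points and the corresponding feet (a point of~$A$ being
its own foot).

Let $x\in Q$ and $x'\in A$. We claim that $\angle_x(x',z)<\pi/8$ for all
$z\in A_1-\{x\}$. If $z$ is on a bridge issuing from~$x$, we may replace it
by the foot of this bridge. So let $z$ be in~$A$ or on a bridge issuing from
another point of~$Q$, and let $z'$ be its foot. Then $d(x,[x',z'])\geq8$. If
$z\notin A$, Claim~\ref{c:rot}(i) gives $d(x,[z',z])\geq23$. Hence
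$d(x,[x',z])\geq7$, and the claim follows from~\eqref{e:angle}. Together
with Claim~\ref{c:rot}(ii), it gives
\begin{equation}
\label{e:turn}
 \angle_x(z_1,gz_2)>\pi/2\qquad
 \text{for }x\in Q,\ \ g\in\Lambda_x-\{1\},\ \ z_1,z_2\in A_1-\{x\}.
\end{equation}
In particular no such~$g$ preserves~$A$, so $W_A$ acts freely on~$Q$.

Let $Q_0$ be a set of representatives of the orbits. Let $\Phi$ be the
abstract free product of~$W_A$ and the groups $\Lambda_x$, $x\in Q_0$. It
acts on~$\wt Z$ through its natural map to~$\Lambda$. Its Bass--Serre tree
has vertices $wW_A$ and $w\Lambda_x$, for $w\in\Phi$ and $x\in Q_0$, and
$wW_A$ is joined to $w\Lambda_x$. We associate the set~$wA_1$ to the vertex
$wW_A$, and the point~$wx$ to the vertex $w\Lambda_x$. Since $W_A$ acts
freely on~$Q$, distinct neighbors of a vertex $wW_A$ give distinct points
of~$P$.

Take two distinct vertices $wW_A$, $w'W_A$ and points $a\in wA_1$,
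$b\in w'A_1$. Let $y_1,\dots,y_k$ be the points associated to the vertices
of the second kind on the path between these two vertices. Consider the
sequence $a,y_1,\dots,y_k,b$, from which we omit $a$ if $a=y_1$ and $b$ if
$b=y_k$. Two consecutive terms lie in a common translate of~$A_1$. If at
least three terms remain, Lemma~\ref{l:broken} applies, by
Claim~\ref{c:rot}(i) and~\eqref{e:turn}. This has two consequences.

First, $\Phi\to\Lambda$ is injective. Indeed, a non-trivial element~$w'$ of
the kernel would lie outside~$W_A$. Taking $w=1$ and $a=b\in A$, we would
have $y_1,y_k\in Q$. No term would be omitted, and Lemma~\ref{l:broken}
would give $a\neq b$.

Second, $\Phi A_1$ is $7$-quasiconvex, and so is its closure~$A_2$. Put
$A'=N_7(A_2)$. The quadrilateral formed by two points of~$A'$ and nearest
points of~$A_2$ has three sides in~$A'$. So $A'$ is $2$-quasiconvex.

Finally, let $x$ be a point of~$P$ outside
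$\Phi\cdot\bigl((P\cap A)\cup Q\bigr)$. Its distance to every translate
of~$A$ by~$\Phi$ exceeds~$17$, and its distance to every translate of a
bridge is at least~$23$. Hence $d(x,A')\geq10$. It follows that
$P\cap A'=\Phi\cdot\bigl((P\cap A)\cup Q\bigr)$, that $W_{A'}=\Phi$, and that
$A'$ is a windmill.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:free}]
A single point of~$P$ is a windmill. Starting from it and applying
Lemma~\ref{l:wind} repeatedly, we get windmills~$A$ which exhaust~$\wt Z$.
The group $W$ is the increasing union of the groups~$W_A$. Each of these is
obtained from the preceding one by adding free factors~$\Lambda_x$.
\end{proof}

\section{Asphericity of the quotient}
\label{s:asph}

The use of rotation families to construct aspherical spaces with cone points
goes back to Gromov and Coulon \cite{Cou}. Here it takes the following form.

\begin{prop}
\label{p:asph}
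The topological space $X$ is aspherical.
\end{prop}

\begin{proof}
By Proposition~\ref{p:free}, $W$ acts on a tree~$T$ with finite vertex
stabilizers, in such a way that $W\backslash T$ is a star with one edge for
each point of~$P_0$. The group $W$ also acts smoothly and properly on the
manifold~$\wt Z$, which is therefore a $W$-CW complex with finite
stabilizers. In both spaces the fixed set of any finite subgroup is
non-empty and convex, hence contractible. Thus both are classifying spaces
for proper actions of~$W$, and they are $W$-equivariantly homotopy
equivalent \cite[Theorem~1.9]{Lu}. Consequently $W\backslash\wt Z$ is
homotopy equivalent to $W\backslash T$, which is contractible.

Since $W$ contains all the point stabilizers of~$\Lambda$, the group
$\Lambda/W$ acts freely and properly on $W\backslash\wt Z$. The quotient
is~$X$.
\end{proof}

\section{Pencils on a finite quotient}
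\label{s:pencil}

In this section $M$ is a connected projective manifold of dimension
$m\geq3$, a finite group~$\Theta$ acts holomorphically on it, and
$F\colon M\to E$ is a $\Theta$-invariant holomorphic map with finitely many
critical points. Let $S$ be the quotient of a smooth fiber of~$F$
by~$\Theta$.

At a critical point~$y$ we choose coordinates in which the
stabilizer~$\Theta_y$ acts by unitary matrices. The Milnor fiber~$U_y$
defined by a small closed ball in these coordinates is $\Theta_y$-invariant.
It has the homotopy type of a bouquet of spheres of dimension $m-1$
\cite{Mil}.

\begin{dfn}
The \emph{vanishing space} at~$y$ is $V_y=U_y/\Theta_y$.
\end{dfn}

For a trivial group~$\Theta$, the following proposition is due to Dimca,
Papadima and Suciu \cite{DPS2} (see also \cite{NP}). We carry out their
argument equivariantly.

\begin{prop}
\label{p:pencil}
Suppose that $M/\Theta$ is aspherical, that
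$\pi_1(M/\Theta)\to\pi_1(E)$ is onto, and that all vanishing spaces are
simply connected. Then $S$ is connected and $G=\pi_1(S)$ is a projective
group. For every ring~$R$ and every~$i$ there is an isomorphism of
$RG$-modules
\begin{equation}
\label{e:hom}
 \wt H_i(\wt S;R)\simeq\bigoplus_{\pi_1(E)}\ \bigoplus_y\
 RG\otimes_R\wt H_i(V_y;R),
\end{equation}
where $y$ runs over representatives of the $\Theta$-orbits of critical
points.
\end{prop}

\begin{proof}
Let $\hat M=M\times_E\CC$, with its proper projection
$\hat F\colon\hat M\to\CC$. The space $J=\hat M/\Theta$ is a connected
covering of $M/\Theta$, so it is aspherical. The $\Theta$-orbits of critical
points of~$\hat F$ are indexed as the sum in~\eqref{e:hom}.

Let $\Delta$ be a small closed disk about a critical value and let
$t\in\partial\Delta$. Choose a $\Theta$-invariant family of disjoint Milnor
balls~$B_y$ about the critical points above this value, and put
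$T_y=B_y\cap\hat F^{-1}(\Delta)$. Outside the interiors of the balls,
$\hat F$ is a trivial fibration over~$\Delta$. Hence $\hat F^{-1}(\Delta)$
retracts by deformation onto $\hat F^{-1}(t)\cup\bigcup_yT_y$. Here $T_y$
meets the fiber in~$U_y$, and $T_y$ is a deformation retract of~$B_y$.

These trivializations and retractions come from vector fields which are
subject only to convex $\Theta$-invariant conditions. Averaging the vector
fields makes them equivariant. In particular $T_y/\Theta_y$ is a deformation
retract of the cone $B_y/\Theta_y$, so it is contractible. Up to homotopy,
$\hat F^{-1}(\Delta)/\Theta$ is thus obtained from $\hat F^{-1}(t)/\Theta$
by attaching one cone over~$V_y$ for each orbit of critical points
above~$\Delta$.

Now exhaust~$\CC$ by closed topological disks whose boundaries avoid the
critical values. We take the first one to contain no critical value, and
each of the following ones to contain one more. Away from the critical
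values $\hat F$ is equivariantly locally trivial. So at each step we attach
cones as above, and their attaching maps can be moved into~$S$ along a path
of regular values. We conclude that $J$ is homotopy equivalent, relative
to~$S$, to a space obtained by attaching to~$S$ one cone over~$V_y$ for each
summand in~\eqref{e:hom}.

The $V_y$ are connected and simply connected. Therefore $S$ is connected
and $\pi_1(S)=\pi_1(J)$. As $\wt J$ is contractible, we have
$\wt H_i(\wt S;R)\simeq H_{i+1}(\wt J,\wt S;R)$. The lifts of each cone are
permuted simply transitively by~$G$, and excision gives~\eqref{e:hom}.

Finally, $S$ is a normal projective variety with quotient singularities. A
resolution of such a variety induces an isomorphism of fundamental groups
\cite[Theorem~7.8]{Ko1}. So $G$ is projective.
\end{proof}

\section{The vanishing spaces}
\label{s:local}

Let $h\colon C\to E$ be a double cover branched at two points. The curve~$C$
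has genus two, and $h$ is onto on fundamental groups. For $r\geq1$ we take
\begin{equation}
\label{e:data}
 M=Z\times C^r,\qquad\Theta=\langle\tau\rangle,\qquad
 F(z,c_1,\dots,c_r)=f(z)+\sum_{j=1}^rh(c_j),
\end{equation}
where $f$ is given by Lemma~\ref{l:f} and $\tau$ acts trivially on~$C^r$.
Here $m=n+r$. The critical set of~$F$ is the product of those of its
summands, so it is finite. Every fixed point of~$\tau$ in~$Z$ is critical
for~$f$, since $\tau$ fixes no non-zero covector there. Hence some critical
point~$y$ of~$F$ has $\Theta_y=\Theta$.

\begin{lem}
\label{l:local}
Let $y$ be a critical point of~$F$. The space $V_y$ is simply connected,
and for $i\leq n+r-2$ we have
\begin{equation*}
 \wt H_i(V_y)\simeq
 \begin{cases}
  \ZZ/p\ZZ&\text{if $\Theta_y=\Theta$ and $i-r$ is odd and positive,}\\
  0&\text{otherwise.}
 \end{cases}
\end{equation*}
\end{lem}

\begin{proof}
The Milnor fiber $U=U_y$ is $(m-2)$-connected. This settles the case where
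$\Theta_y$ is trivial. Suppose that $\Theta_y=\Theta$, and write $V=V_y$.

In suitable coordinates centered at~$y$ and at~$F(y)$, the map is
$f(z)+w_1^2+\dots+w_r^2$. The group acts trivially on~$w$, and it acts on~$z$
linearly and freely outside the origin. Its fixed set $\Sigma\subset U$ is
the Milnor fiber of $w_1^2+\dots+w_r^2$. So $\Sigma$ is non-empty and
homotopy equivalent to~$S^{r-1}$. Since $U$ is simply connected and $\Theta$
has a fixed point in it, $V$ is simply connected \cite{Arm}.

For $b\leq m-2$, the boundary map $H_b(U,\Sigma)\to\wt H_{b-1}(\Sigma)$ is an
isomorphism. In this range $H_b(U,\Sigma)$ is therefore zero, except for
$b=r$, where it is $\ZZ$ with the trivial action. The action on $U-\Sigma$
is free. So, for an equivariant triangulation, the relative chains of
$(U,\Sigma)$ form a complex of free $\ZZ\Theta$-modules. Its coinvariants are
the relative chains of $(V,\Sigma)$. This gives a spectral sequence
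\begin{equation*}
 E^2_{a,b}=H_a\bigl(\Theta;H_b(U,\Sigma)\bigr)\ \Longrightarrow\
 H_{a+b}(V,\Sigma).
\end{equation*}
Its only non-zero row with $b\leq m-2$ is the row $b=r$. It follows that
\begin{equation*}
 H_i(V,\Sigma)\simeq H_{i-r}(\Theta;\ZZ)\qquad\text{for }i\leq m-2,
\end{equation*}
and that $H_r(U,\Sigma)\to H_r(V,\Sigma)$ is an isomorphism. The boundary
map $H_r(V,\Sigma)\to\wt H_{r-1}(\Sigma)$ is then an isomorphism too. The
exact sequence of $(V,\Sigma)$ now gives $\wt H_i(V)=0$ for $i\leq r$, and
$H_i(V)\simeq H_{i-r}(\Theta;\ZZ)$ for $r<i\leq m-2$. Since $\Theta$ is
cyclic of order~$p$, this is the assertion.
\end{proof}

\begin{prop}
\label{p:block}
Let $p$ be a prime, $n\geq3$ and $r\geq1$. There is a finite connected
complex $S=S(p,n,r)$ whose fundamental group~$G$ is projective and which has
the following properties for every ring~$R$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
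\item If $p$ is invertible in~$R$, then $\wt H_i(\wt S;R)=0$ for
$i\leq n+r-2$.
\item If $p$ is not invertible in~$R$, then $\wt H_i(\wt S;R)=0$ for
$i\leq r$, and $H_{r+1}(\wt S;R)$ is not a finitely generated $RG$-module.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Proposition~\ref{p:pencil} to~\eqref{e:data}. The space
$M/\Theta=X\times C^r$ is aspherical by Proposition~\ref{p:asph}. Its
fundamental group maps onto $\pi_1(E)$ because $\pi_1(C)$ does. The
vanishing spaces are simply connected by Lemma~\ref{l:local}. The resulting
projective variety~$S$ can be triangulated as a finite complex.

The vanishing statements follow from~\eqref{e:hom}, Lemma~\ref{l:local} and
the universal coefficient theorem. Since $n\geq3$, the degree $r+1$ is in
the range of that lemma. So $H_{r+1}(V_y;R)=R/pR$ for at least one~$y$. If
$p$ is not invertible, \eqref{e:hom} expresses $H_{r+1}(\wt S;R)$ as a direct
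sum with infinitely many non-zero summands. Such a module is not finitely
generated.
\end{proof}

\section{A Bestvina--Brady theorem for projective groups}
\label{s:main}

\begin{theo}
\label{t:main}
Let $L$ be a finite simply connected complex with $\wt H_*(L;\QQ)\neq0$.
There is a smooth complex projective surface whose fundamental group~$G_L$
satisfies, for every non-zero commutative ring~$R$ and every $k\geq1$,
\begin{equation*}
 G_L\text{ is of type }\FP_k(R)\quad\Longleftrightarrow\quad
 \wt H_i(L;R)=0\text{ for all }i<k.
\end{equation*}
\end{theo}

\begin{proof}
Let $d\geq2$ be the least integer with $\wt H_d(L;\QQ)\neq0$. Let
$\mathcal P$ be the finite set of primes which divide the order of some
$\wt H_i(L)$ with $i<d$. For $p\in\mathcal P$, let $d_p\geq2$ be the least
such~$i$. Given a ring~$R$, put
\begin{equation*}
 e=\min\bigl(\{d\}\cup
 \{\,d_p\mid p\in\mathcal P\text{ is not invertible in }R\,\}\bigr).
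\end{equation*}
For $i<e$, the group $\wt H_i(L)$ is finite and its order is invertible
in~$R$. On the other hand $\wt H_e(L)\otimes R\neq0$. By the universal
coefficient theorem, $e$ is the least degree in which $\wt H_*(L;R)$ is not
zero. We must therefore find a projective group, independent of~$R$, which
is of type $\FP_k(R)$ exactly for $k\leq e$.

Let $S_0$ be a smooth fiber of the map $C^{d+1}\to E$ which is the sum of
$d+1$ copies of~$h$. This is the example of \cite{DPS2}. The critical points
are non-degenerate, so the vanishing spaces have the homotopy type of~$S^d$.
We apply Proposition~\ref{p:pencil} with a trivial group. It shows that
$\wt H_i(\wt S_0;R)$ vanishes for $i<d$, and is not finitely generated over
$R\pi_1(S_0)$ for $i=d$. Now put
\begin{equation*}
 S_L=S_0\times\prod_{p\in\mathcal P}S(p,d+1,d_p-1),\qquad G_L=\pi_1(S_L).
\end{equation*}
The group $G_L$ is a product of projective groups. By the Lefschetz
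hyperplane theorem, it is the fundamental group of a smooth projective
surface.

By the above and Proposition~\ref{p:block}, the universal cover of each
factor of~$S_L$ has no reduced homology over~$R$ in degrees less than~$e$.
Its reduced chain complex is then homotopy equivalent to a complex of
projective $R$-modules which vanishes in these degrees. Taking tensor
products, we get $\wt H_i(\wt S_L;R)=0$ for $i<e$.

By the definition of~$e$, there is a factor~$S'$ for which $H_e(\wt S';R)$
is not finitely generated over $R\pi_1(S')$. It is $S_0$ if $e=d$. Otherwise
it is the factor of a non-invertible prime~$p$ with $d_p=e$. The projection
$\wt S_L\to\wt S'$ is equivariant and is onto in homology. So
$H_e(\wt S_L;R)$ is not finitely generated over~$RG_L$, and
Lemma~\ref{l:FP} completes the proof.
\end{proof}

The example mentioned in the introduction is obtained with
$L=(S^2\cup_pe^3)\vee S^k$, where the $3$-cell is attached by a map of
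degree~$p$.

\begin{rem}
\label{r:acyclic}
The hypothesis $\wt H_*(L;\QQ)\neq0$ is needed in our proof because
Lemma~\ref{l:local} controls the vanishing spaces only in degrees less than
$m-1$. We do not know whether there is a projective group of type
$\FP_\infty(\QQ)$ which is not of type $\FP_\infty(\ZZ)$.
\end{rem}

\end{document}
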